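\documentclass[a4paper]{amsart}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}

\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\Ab}{\mathsf{Ab}}
\newcommand{\Coloc}{\operatorname{\mathsf{Coloc}}}
\newcommand{\cosupp}{\operatorname{cosupp}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\lhom}{\operatorname{hom}^{\ell}}
\newcommand{\rhom}{\operatorname{hom}^{r}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Loc}{\operatorname{\mathsf{Loc}}}
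\newcommand{\Mod}{\operatorname{\mathsf{Mod}}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Spc}{\operatorname{Spc}}
\newcommand{\StMod}{\operatorname{\mathsf{StMod}}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\xra}{\xrightarrow}
\newcommand{\wh}{\widehat}

\def\mcB{\mathcal{B}}
\def\mcM{\mathcal{M}}
\def\mcP{\mathcal{P}}
\def\mcQ{\mathcal{Q}}
\def\mcS{\mathcal{S}}
\def\mcV{\mathcal{V}}
\def\mcX{\mathcal{X}}
\def\sfC{\mathsf C}
\def\sfD{\mathsf D}
\def\sfL{\mathsf L}
\def\sfN{\mathsf N}
\def\sfT{\mathsf T}
\def\bbQ{\mathbb Q}
\def\bbZ{\mathbb Z}

\newcommand{\Tc}{\sfT^{\mathsf c}}
\newcommand{\fJ}{\mathfrak{J}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\gam}{\varGamma}
\newcommand{\lam}{\varLambda}

\title[Colocalising subcategories]{Colocalising subcategories of stratified \\ monoidal triangulated categories}
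\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
The Hom closed colocalising subcategories of any stratified monoidal triangulated category are classified. In particular, stratification implies costratification. This answers a question of Barthel, Castellana, Heard, and Sanders, and generalises a theorem of Benson, Iyengar, Krause, and Pevtsova on finite group schemes. No braiding, model, or large cardinal axiom is needed. The role of $\pi$-points is taken over by certain pure-injective objects, each of which belongs to every Hom closed colocalising subcategory to which it is not left orthogonal.
\end{abstract}

\maketitle

\section{Introduction}

Let $\sfT$ be a rigidly compactly generated monoidal triangulated category, for instance the stable module category of a finite dimensional Hopf algebra. The tensor product need not be symmetric, and \emph{tensor closed} always refers to both sides. A \emph{weak ring} is an object $W$ with a morphism $u\colon\one\to W$ such that $W\otimes u$ is a split monomorphism; any ring object is one. We say that $\sfT$ is \emph{stratified} by a set $\{\sfT_x\}_{x\in\mcX}$ of pairwise distinct minimal tensor closed localising subcategories if these generate $\sfT$ and each contains a non-zero weak ring. The cosupport of an object $M$ is then
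\[
\cosupp(M):=\{x\in\mcX\mid \Hom(X,M)\neq 0\text{ for some }X\in\sfT_x\}.
\]
We prove that this invariant classifies the Hom closed colocalising subcategories.

\begin{theorem}
\label{th:main}
Suppose that $\sfT$ is stratified by $\{\sfT_x\}_{x\in\mcX}$. Then the Hom closed colocalising subcategories of $\sfT$ correspond bijectively to the subsets of $\mcX$, via
\[
\sfC\longmapsto\bigcup_{M\in\sfC}\cosupp(M).
\]
\end{theorem}

Here \emph{colocalising} means full, triangulated, and closed under products, while \emph{Hom closed} means stable under the right adjoints of $X\otimes-$ and $-\otimes X$ for every object $X$. The proof is at the end of Section~\ref{se:cogenerators}, and it also yields the following.

\begin{corollary}
\label{co:perp}
If $\sfT$ is stratified, then $\sfL\mapsto\sfL^\perp$ and $\sfC\mapsto{}^\perp\sfC$ are mutually inverse bijections
\[
\left\{\begin{gathered}\text{tensor closed localising}\\ \text{subcategories of $\sfT$}\end{gathered}\right\}
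\;\longleftrightarrow\;
\left\{\begin{gathered}\text{Hom closed colocalising}\\ \text{subcategories of $\sfT$}\end{gathered}\right\}.
\]
\end{corollary}

We do not know whether the condition on weak rings can be dropped. It is automatic for the three standard notions of stratification, as we check in Section~\ref{se:support}.

\begin{corollary}
\label{co:standard}
Consider one of the following theories of support and cosupport.
\begin{enumerate}[\quad\rm(1)]
\item The theory attached to an action of a graded commutative noetherian ring $R$ on $\sfT$, with $\mcX=\supp_R\sfT$; see \cite{BIK08,BIK12}.
\item For $\sfT$ symmetric with weakly noetherian Balmer spectrum $\mcX=\Spc\Tc$, the theory given by the Balmer--Favi idempotents; see \cite{BHS,BCHS}.
\item For $\sfT$ symmetric, the homological theory, with $\mcX$ the homological spectrum; see \cite{Balmer:big,BHSZ}.
\end{enumerate}
If support induces a bijection from the tensor closed localising subcategories of $\sfT$ to the subsets of $\mcX$, then cosupport induces a bijection from the Hom closed colocalising subcategories of $\sfT$ to the subsets of $\mcX$.
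\end{corollary}

In short, stratification implies costratification. The converse is known in the symmetric case, for canonical ring actions by \cite[Theorem~9.7]{BIK12} and in setting (2) by \cite{BCHS}. So there the two notions are equivalent.

Colocalising subcategories were classified by Neeman~\cite{Neeman} for the derived category of a commutative noetherian ring. The Hom closed ones were classified by Benson, Iyengar, and Krause~\cite{BIK12} for finite groups, and by the same authors and Pevtsova \cite[Theorem~1.1]{BIKP:coloc} for finite group schemes over a field. The last result is our starting point. It has since been extended to finite flat group schemes over noetherian rings~\cite{BBIKP}, and there is a version for noetherian separated schemes~\cite{Verasdanis}. Barthel, Castellana, Heard, and Sanders obtained many more cases by descent, and left open whether every stratified category is costratified \cite[Introduction, Theme~II]{BCHS}. Corollary~\ref{co:standard}(2) settles this question. Section~\ref{se:support} contains applications to Hopf algebras, supergroup schemes, permutation modules, and equivariant spectra. In each of them the classification of localising subcategories is an input.

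The difficulty is that a colocalising subcategory is not known in advance to be of the form $\sfL^\perp$. For categories with a combinatorial model this follows from Vop\v{e}nka's principle, by work of Casacuberta, Guti\'errez, and Rosick\'y~\cite{CGR}. Without that axiom, the closest general result is the recent theorem of Barthel, Castellana, Heard, Sanders, and Zou~\cite{BCHSZ} that homological stratification is equivalent to the classification of cohomological Bousfield classes by cosupport. It determines the left orthogonal of the Hom closed colocalising subcategory cogenerated by an object. Here we determine the subcategory itself, working in ZFC.

The proof in \cite{BIKP:coloc} is organised around the point modules attached to $\pi$-points, and we follow that plan. Our \emph{point objects} are a one-sided version of the pure-injective objects that Balmer, Krause, and Stevenson~\cite{BKS} attach to homological residue fields. There are two new steps, and neither assumes that $\sfT$ is stratified. Theorem~\ref{th:summand} shows that a point object with a non-zero morphism to $M$ can be obtained from $M$ by taking function objects, a product, and a direct summand. Theorem~\ref{th:pure} shows that $\Coloc(\mcQ)=({}^\perp\mcQ)^\perp$ for any class $\mcQ$ of pure-injective objects in any compactly generated triangulated category. These take the place of Theorems~4.8 and 4.4 of \cite{BIKP:coloc}, whose proofs depend on quasi-elementary subgroup schemes and on extensions of the base field.

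\section{Recollections}

This section fixes notation and lists the standard facts that we use. Let $\sfT$ be a compactly generated triangulated category with suspension $\Sigma$, and let $\Tc$ be its subcategory of compact objects. The letters $A,B,C,D$ always denote compact objects. When they are used as indices, they range over a small skeleton of $\Tc$.

\subsection*{Orthogonal subcategories}
For a class of objects $\mcM$, let $\Loc(\mcM)$ and $\Coloc(\mcM)$ be the smallest localising and colocalising subcategories containing it. Both are closed under direct summands. Set
\begin{align*}
{}^\perp\mcM&:=\{X\mid\Hom(X,\Sigma^nM)=0\text{ for all }M\in\mcM,\ n\in\bbZ\},\\
\mcM^\perp&:=\{X\mid\Hom(\Sigma^nM,X)=0\text{ for all }M\in\mcM,\ n\in\bbZ\}.
\end{align*}
The first is localising and the second is colocalising. If a localising subcategory $\sfL$ is generated by a set, then its inclusion has a right adjoint, and therefore
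\begin{equation}
\label{eq:double}
{}^\perp(\sfL^\perp)=\sfL;
\end{equation}
see \cite[Sections~4.9, 5.2, and 7.2]{Krause:loc}.

\subsection*{Purity}
Let $\Mod\Tc$ be the Grothendieck category of additive functors $(\Tc)^{\mathrm{op}}\to\Ab$, and write $\wh X$ for the restriction of $\Hom(-,X)$ to $\Tc$. A morphism $f$ in $\sfT$ is \emph{phantom} if $\wh f=0$, and is a \emph{pure monomorphism} if $\wh f$ is a monomorphism. An object $Q$ is \emph{pure-injective} if every pure monomorphism with source $Q$ splits. The next result is due to Krause \cite[Theorem~1.8, Corollary~1.9, and Section~2]{Krause:smash}.

\begin{theorem}
\label{th:purity}
The following hold in $\sfT$.
\begin{enumerate}[\quad\rm(1)]
\item An object $Q$ is pure-injective if and only if $\Hom(-,Q)$ annihilates all phantom morphisms. In that case $\wh Q$ is injective, and the map $\Hom(X,Q)\to\Hom(\wh X,\wh Q)$ is bijective for all $X$.
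\item Every injective object of $\Mod\Tc$ is isomorphic to $\wh Q$ for a pure-injective $Q$.
\item Every homological functor $H\colon\sfT\to\Ab$ that preserves coproducts is of the form $X\mapsto H'(\wh X)$, where $H'$ is exact and preserves coproducts. In particular, each element of $H(X)$ is in the image of $H(b)$ for some morphism $b\colon B\to X$ with $B$ compact.\qed
\end{enumerate}
\end{theorem}

\subsection*{Monoidal structure}
We call $\sfT$ a \emph{rigidly compactly generated monoidal triangulated category} if it has a monoidal structure $(\otimes,\one)$ that is exact and preserves coproducts in each variable, the unit $\one$ is compact, and each compact object has a compact left dual and a compact right dual. This is assumed from now on, unless stated otherwise. Associativity and unit constraints are suppressed.

The category $\Tc$ is then closed under $\otimes$. It has a duality $C\mapsto C^*$, and there are isomorphisms, natural in all variables,
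\begin{equation}
\label{eq:dual}
\begin{aligned}
\Hom(X,Y\otimes C)&\cong\Hom(X\otimes C^*,Y),\\
\Hom(X,C^*\otimes Y)&\cong\Hom(C\otimes X,Y).
\end{aligned}
\end{equation}
They are induced by an evaluation $C\otimes C^*\to\one$ and a coevaluation $\one\to C^*\otimes C$. Every compact object is isomorphic to one of the form $C^*$. Brown representability provides function objects, with natural isomorphisms
\[
\Hom(Y,\lhom(X,Z))\cong\Hom(X\otimes Y,Z)\cong\Hom(X,\rhom(Y,Z)).
\]
By \eqref{eq:dual} one has $C^*\otimes Y\cong\lhom(C,Y)$ and $Y\otimes C\cong\rhom(C^*,Y)$.

\begin{lemma}
\label{le:phantom}
Let $X$ be an object of $\sfT$.
\begin{enumerate}[\quad\rm(1)]
\item Any morphism $D\to X\otimes Y$ with $D$ compact factors through $X\otimes b$ for some $b\colon B\to Y$ with $B$ compact.
\item If $f$ is phantom, so are $X\otimes f$ and $f\otimes X$.
\item If $Q$ is pure-injective, so are $\lhom(X,Q)$ and $\rhom(X,Q)$, and hence so is $C\otimes Q\otimes D$ for all compact $C$ and $D$.
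\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply Theorem~\ref{th:purity}(3) to $\Hom(D,X\otimes-)$. Part (2) follows from (1) and its mirror image. Part (3) follows from (2) and Theorem~\ref{th:purity}(1), by adjunction.
\end{proof}

A localising subcategory is \emph{tensor closed} if it is stable under $X\otimes-$ and $-\otimes X$ for all $X$. A colocalising subcategory is \emph{Hom closed} if it is stable under $\lhom(X,-)$ and $\rhom(X,-)$ for all $X$. The smallest such subcategories containing $\mcM$ are denoted $\Loc^\otimes(\mcM)$ and $\Coloc^{\Hom}(\mcM)$. A subcategory of either kind is \emph{minimal} if it is non-zero and contains no other non-zero subcategory of that kind. By adjunction, $\sfL^\perp$ is Hom closed when $\sfL$ is tensor closed, and ${}^\perp\sfC$ is tensor closed when $\sfC$ is Hom closed.

\begin{remark}
\label{re:closure}
Since $\sfT=\Loc(\Tc)$, a localising subcategory is tensor closed once it is stable under tensoring with compact objects on both sides. Write $\overline{\mcM}$ for the class of objects $C\otimes M\otimes D$ with $M\in\mcM$ and $C,D$ compact. Then $\Loc^\otimes(\mcM)=\Loc(\overline{\mcM})$, so \eqref{eq:double} applies to $\Loc^\otimes(\mcM)$ when $\mcM$ is a set. Moreover, \eqref{eq:dual} shows that ${}^\perp\overline{\mcM}$ is tensor closed and that $\overline{\mcM}\subseteq\Coloc^{\Hom}(\mcM)$.
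\end{remark}

\subsection*{Weak rings}
This terminology is Balmer's \cite{Balmer:big}. The basic example is an endomorphism object.

\begin{lemma}
\label{le:end}
For any object $Z$, the object $W=\lhom(Z,Z)$ is a weak ring, with $u\colon\one\to W$ adjoint to $\id_Z$. A morphism $g\colon X\to\one$ satisfies $ug=0$ if and only if $Z\otimes g=0$.
\end{lemma}

\begin{proof}
Let $\varepsilon\colon Z\otimes W\to Z$ be the counit, so that $\varepsilon(Z\otimes u)=\id_Z$. Let $m\colon W\otimes W\to W$ be adjoint to $\varepsilon(\varepsilon\otimes W)$. Then $m(W\otimes u)$ is adjoint to $\varepsilon(Z\otimes u)\varepsilon=\varepsilon$, so it is the identity. Finally, $ug$ is adjoint to $Z\otimes g$.
\end{proof}

\section{Point objects}

In this section we construct point objects and find criteria for them to belong to a given localising or colocalising subcategory.

\subsection*{Saturated ideals}
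Let $\fJ$ be an ideal of morphisms in the additive category $\Tc$. Following Krause~\cite{Krause:quot}, we call $\fJ$ \emph{saturated} if for every exact triangle $A\xra{\alpha}B\xra{\beta}C\to\Sigma A$ and every morphism $\varphi\colon B\to D$ in $\Tc$,
\[
\beta\in\fJ\ \text{ and }\ \varphi\alpha\in\fJ\quad\Longrightarrow\quad\varphi\in\fJ.
\]
The morphisms annihilated by a homological functor $H\colon\Tc\to\Ab$ form a saturated ideal, since $H(\beta)=0$ forces $H(\alpha)$ to be surjective. The same holds for a contravariant cohomological functor, where $H(\alpha)$ is forced to be injective. Intersections of saturated ideals are saturated, and so are unions of chains.

We call $\fJ$ \emph{admissible} if it is saturated, does not contain $\id_\one$, and contains $g\otimes D$ for all $g\in\fJ$ and $D\in\Tc$. The last condition is one-sided. By Zorn's lemma, every admissible ideal is contained in a maximal one.

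\begin{definition}
Let $\fJ$ be a maximal admissible ideal. The \emph{point object} corresponding to $\fJ$ is the pure-injective object $E$ for which $\wh E$ is an injective envelope of $\wh\one/\fJ(-,\one)$.
\end{definition}

It exists by Theorem~\ref{th:purity}, and the point objects form a set up to isomorphism. The class of $\id_\one$ gives a morphism $\eta\colon\one\to E$ such that, for $g\colon C\to\one$ in $\Tc$,
\begin{equation}
\label{eq:eta}
\eta g=0\quad\Longleftrightarrow\quad g\in\fJ.
\end{equation}
In particular $E\ne0$.

\begin{remark}
When $\sfT$ is symmetric, this is a reformulation of the construction of the objects $E_\mcB$ attached to homological primes in \cite{BKS,Balmer:big}. In that case Proposition~\ref{pr:weak} is contained in those papers, and Proposition~\ref{pr:exist} amounts to Balmer's theorem that homological support detects weak rings. We prove both directly, without symmetry. For a homological spectrum in the non-symmetric setting, see~\cite{NVY}.
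\end{remark}

\begin{lemma}
\label{le:killed}
Let $E$ be the point object corresponding to $\fJ$. Then $\Hom(\beta,E)=0$ for all $\beta\in\fJ$.
\end{lemma}

\begin{proof}
Suppose that $\beta\colon B\to C$ is in $\fJ$ and that $x\beta\neq0$ for some $x\colon C\to E$. The image of $\wh\eta$ is essential in $\wh E$. So after composing $\beta$ with a suitable morphism $B'\to B$ in $\Tc$, we may assume that $x\beta=\eta\varphi\neq0$ for some $\varphi\colon B\to\one$. Choose an exact triangle $A\xra{\alpha}B\xra{\beta}C\to\Sigma A$. Then $\eta\varphi\alpha=x\beta\alpha=0$, so $\varphi\alpha\in\fJ$. As $\fJ$ is saturated, $\varphi\in\fJ$, and this contradicts \eqref{eq:eta}.
\end{proof}

\begin{proposition}
\label{pr:weak}
Let $E$ be the point object corresponding to $\fJ$.
\begin{enumerate}[\quad\rm(1)]
\item There is a morphism $\mu\colon E\otimes E\to E$ with $\mu(E\otimes\eta)=\id_E$.
\item One has $E\otimes g=0$ for all $g\in\fJ$.
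\end{enumerate}
\end{proposition}

\begin{proof}
(1) Write $(-)^\vee=\Hom_\bbZ(-,\bbQ/\bbZ)$. Brown representability yields an object $Z$ with
\[
\Hom(-,Z)\cong\Hom(\one,-\otimes E)^\vee.
\]
This functor annihilates phantom morphisms by Lemma~\ref{le:phantom}(2), so $Z$ is pure-injective. From \eqref{eq:dual} we get isomorphisms, natural in $C$,
\begin{equation}
\label{eq:Z}
\Hom(D^*,Z\otimes C)\cong\Hom(\one,D^*\otimes C^*\otimes E)^\vee\cong\Hom(C\otimes D,E)^\vee.
\end{equation}

We claim that a morphism $g\colon C\to\one$ is in $\fJ$ if and only if $Z\otimes g=0$. If $g\in\fJ$, then $\Hom(g\otimes D,E)=0$ for all $D$ by Lemma~\ref{le:killed}. Thus $Z\otimes g$ is phantom by \eqref{eq:Z}, and it is zero because its target $Z$ is pure-injective. Conversely, if $Z\otimes g=0$, then \eqref{eq:Z} with $D=\one$ gives $\Hom(g,E)=0$. So $\eta g=0$ and $g\in\fJ$.

Now consider the weak ring $W=\lhom(Z,Z)$ of Lemma~\ref{le:end}, with unit $u$ and a retraction $m$ of $W\otimes u$. By the claim, $\wh u$ has kernel $\fJ(-,\one)$. Since $W$ is pure-injective by Lemma~\ref{le:phantom}(3), there is a morphism $i\colon E\to W$ with $i\eta=u$. The kernel of $\wh{\imath}$ meets the essential subobject $\wh\one/\fJ(-,\one)$ trivially. Hence $i$ is a pure monomorphism, and it has a retraction $p$. For $\mu:=pm(i\otimes i)$ one obtains
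\[
\mu(E\otimes\eta)=pm(i\otimes u)=pm(W\otimes u)i=pi=\id_E.
\]

(2) If $g\in\fJ$ has target $\one$, then $E\otimes g=\mu(E\otimes\eta g)=0$. For an arbitrary $g\colon B\to C$ in $\fJ$, let $g'\colon B\otimes C^*\to\one$ be the composite of $g\otimes C^*$ with the evaluation. Then $g'\in\fJ$, so $E\otimes g'=0$. It remains to note that $g$ is the composite
\[
B\lra B\otimes C^*\otimes C\xra{\ g'\otimes C\ }C.\qedhere
\]
\end{proof}

\subsection*{Point objects in localising subcategories}
Point objects are weak rings, by the preceding result. In the other direction, every non-zero weak ring builds a point object.

\begin{proposition}
\label{pr:exist}
Let $W$ be a non-zero weak ring. Then there is a point object $E$ that is a direct summand of $E\otimes W$. In particular, $E\in\Loc^\otimes(W)$.
\end{proposition}

\begin{proof}
Let $\fJ_0$ consist of the morphisms $g$ in $\Tc$ for which $W\otimes g$ is phantom. This is the common annihilator of the functors $\Hom(D,W\otimes-)$, so it is a saturated ideal. It is stable under $-\otimes D$ by Lemma~\ref{le:phantom}(2), and it omits $\id_\one$ since $W\neq0$. Choose a maximal admissible ideal $\fJ\supseteq\fJ_0$, with point object $E$.

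Complete the unit of $W$ to an exact triangle $F\xra{\xi}\one\xra{u}W\to\Sigma F$. As $W\otimes u$ is a split monomorphism, $W\otimes\xi=0$. Thus $\xi b\in\fJ$ for every $b\colon B\to F$ with $B$ compact, and so $E\otimes\xi b=0$ by Proposition~\ref{pr:weak}. Lemma~\ref{le:phantom}(1) now shows that $E\otimes\xi$ is phantom. Its target $E$ is pure-injective, so $E\otimes\xi=0$ and $E\otimes u$ is a split monomorphism.
\end{proof}

\subsection*{Point objects in colocalising subcategories}
The next result is the first of the two main steps. It is the one place where the maximality of $\fJ$ is used.

\begin{theorem}
\label{th:summand}
Let $E$ be a point object and $M$ any object with $\Hom(E,M)\neq0$. Then $E$ is a direct summand of a product of objects of the form $\lhom(E,M\otimes D)$ with $D$ compact.
\end{theorem}

\begin{proof}
Let $E$ correspond to $\fJ$, and let $\fJ'$ consist of the morphisms $g$ in $\Tc$ such that
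\[
\Hom(E\otimes g,M\otimes D)=0\quad\text{for all }D\in\Tc.
\]
This is the common annihilator of a family of cohomological functors, so it is a saturated ideal. It is stable under tensoring with compact objects on the right, because \eqref{eq:dual} identifies the map $\Hom(E\otimes g\otimes B^*,M\otimes D)$ with the map $\Hom(E\otimes g,M\otimes D\otimes B)$. It omits $\id_\one$ because $\Hom(E,M)\neq0$. So $\fJ'$ is admissible. It contains $\fJ$ by Proposition~\ref{pr:weak}(2), and therefore $\fJ'=\fJ$.

It follows that for each $g\colon C\to\one$ not in $\fJ$ we can choose a compact object $D_g$ and a morphism $\varphi_g\colon E\to M\otimes D_g$ with $\varphi_g(E\otimes g)\neq0$. With $\mu$ as in Proposition~\ref{pr:weak}(1), let
\[
\psi_g\colon E\lra\lhom(E,M\otimes D_g)
\]
be adjoint to $\varphi_g\mu$. Then $\psi_g\eta g$ is adjoint to
\[
\varphi_g\mu(E\otimes\eta)(E\otimes g)=\varphi_g(E\otimes g),
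\]
so it is non-zero. The $\psi_g$ are the components of a morphism
\[
\psi\colon E\lra\prod_g\lhom(E,M\otimes D_g),
\]
and we have just seen that $\wh\psi$ is injective on the essential subobject $\wh\one/\fJ(-,\one)$ of $\wh E$. Thus $\psi$ is a pure monomorphism. It splits because $E$ is pure-injective.
\end{proof}

\begin{corollary}
\label{co:dichotomy}
Let $\sfC$ be a Hom closed colocalising subcategory. Each point object belongs to exactly one of $\sfC$ and ${}^\perp\sfC$.
\end{corollary}

\begin{proof}
A non-zero object cannot belong to both. If $E\notin{}^\perp\sfC$, then $\Hom(E,M)\ne0$ for some $M\in\sfC$. The objects $\lhom(E,M\otimes D)$ are in $\sfC$, so $E\in\sfC$ by Theorem~\ref{th:summand}.
\end{proof}

\section{Cogenerators and minimality}
\label{se:cogenerators}

Corollary~\ref{co:dichotomy} supplies point objects in a Hom closed colocalising subcategory. To prove Theorem~\ref{th:main} it remains to work out what they cogenerate.

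\subsection*{Pure-injective cogenerators}
In this subsection $\sfT$ is any compactly generated triangulated category; the tensor product plays no role. Given a colocalising subcategory $\sfC$, call a morphism $f$ \emph{$\sfC$-null} if $\Hom(f,M)=0$ for all $M\in\sfC$.

\begin{lemma}
\label{le:approx}
Let $\sfC$ be a colocalising subcategory and $\mcS$ a set of objects. Every object $Y$ fits into an exact triangle
\[
Y'\xra{\ \pi\ }Y\xra{\ h\ }M\lra\Sigma Y'\qquad\text{with }M\in\sfC
\]
that has the following property. If $f\colon S\to Y$ satisfies $S\in\mcS$ and $hf=0$, then $f=\pi f'$ for a $\sfC$-null morphism $f'\colon S\to Y'$.
\end{lemma}

\begin{proof}
Let $X$ be any object. For each $f\colon S\to X$ with $S\in\mcS$ that is not $\sfC$-null, choose a morphism from $X$ to an object of $\sfC$ whose composite with $f$ is non-zero. There is only a set of such $f$, so the chosen morphisms are the components of a single morphism $h_X$ from $X$ to an object of $\sfC$. By construction, a morphism $f\colon S\to X$ with $S\in\mcS$ is $\sfC$-null if and only if $h_Xf=0$.

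Put $h=h_Y$ and complete it to an exact triangle as displayed. In the same way, let $\pi'\colon Y''\to Y'$ be the fibre of $h_{Y'}$. The cone of $\pi\pi'$ is in $\sfC$, by the octahedral axiom. If $hf=0$, then $f$ is $\sfC$-null, so $f=\pi\pi'f''$ for some $f''$. The morphism $f'=\pi'f''$ satisfies $h_{Y'}f'=0$, so it is $\sfC$-null.
\end{proof}

The object $Y'$ may be much larger than $Y$. The next lemma allows us to stay within a fixed set of objects, and it is the reason for requiring pure-injectivity.

\begin{lemma}
\label{le:small}
There is a set of objects $\mcS$, containing a skeleton of $\Tc$, with the following property. Every morphism $f\colon S\to X$ with $S\in\mcS$ has a factorisation
\[
S\xra{\ a\ }S'\xra{\ b\ }X\qquad\text{with }S'\in\mcS
\]
such that $\Hom(a,Q)=0$ for each pure-injective object $Q$ with $\Hom(f,Q)=0$.
\end{lemma}

\begin{proof}
For an object $S$ and a subfunctor $K\subseteq\wh S$, choose a cone $S\to S_K$ of the canonical morphism
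\[
\coprod_{C\in\Tc}\ \coprod_{K(C)}C\lra S.
\]
Let $\mcS_0$ be a skeleton of $\Tc$, and let $\mcS_{n+1}$ consist of the objects $S_K$ with $S\in\mcS_n$ and $K\subseteq\wh S$. Each $\mcS_n$ is a set, and we put $\mcS=\bigcup_{n\ge0}\mcS_n$.

Given $f$, take $K=\Ker\wh f$ and let $a\colon S\to S'=S_K$ be the morphism above. Then $f=ba$ for some $b$, and $\wh a$ vanishes on $K$. Let $q\colon S'\to Q$ be a morphism to a pure-injective object. Since $\wh{qa}$ vanishes on $\Ker\wh f$ and $\wh Q$ is injective, $\wh{qa}$ factors through $\wh f$. By Theorem~\ref{th:purity}(1), $qa$ then factors through $f$. So $qa=0$ if $\Hom(f,Q)=0$.
\end{proof}

\begin{theorem}
\label{th:pure}
For any class $\mcQ$ of pure-injective objects in a compactly generated triangulated category, there is an equality
\[
\Coloc(\mcQ)=({}^\perp\mcQ)^\perp.
\]
\end{theorem}

\begin{proof}
We may assume that $\mcQ$ is closed under $\Sigma^{\pm1}$. Set $\sfC=\Coloc(\mcQ)$ and $\sfD=({}^\perp\mcQ)^\perp$. Clearly $\sfC\subseteq\sfD$. Fix $Y\in\sfD$, and take the triangle of Lemma~\ref{le:approx} for the set $\mcS$ of Lemma~\ref{le:small}.

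We first prove that $\pi\colon Y'\to Y$ is phantom. This amounts to showing that any $f_0\colon S_0\to Y$ with $S_0\in\mcS$ compact and $hf_0=0$ is zero. Suppose that $f_n\colon S_n\to Y$ has been constructed, with $S_n\in\mcS$ and $hf_n=0$. Write $f_n=\pi f'$ with $f'$ a $\sfC$-null morphism. By Lemma~\ref{le:small}, there is a factorisation $f'=ba_n$, where $a_n\colon S_n\to S_{n+1}$ has target in $\mcS$ and
\begin{equation}
\label{eq:null}
\Hom(a_n,Q)=0\quad\text{for all }Q\in\mcQ.
\end{equation}
Put $f_{n+1}=\pi b$. Then $hf_{n+1}=0$ and $f_{n+1}a_n=f_n$.

The homotopy colimit $S_\infty$ of the $a_n$ is defined by an exact triangle
\[
\coprod_nS_n\xra{\ \id-a\ }\coprod_nS_n\lra S_\infty\lra\Sigma\coprod_nS_n.
\]
By \eqref{eq:null}, the map $\Hom(\id-a,Q)$ is the identity for each $Q\in\mcQ$. Hence $S_\infty\in{}^\perp\mcQ$, and so $\Hom(S_\infty,Y)=0$. The $f_n$ are compatible with the $a_n$, so $f_0$ factors through $S_\infty$. Thus $f_0=0$, as required.

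The object $Y'$ is again in $\sfD$, so we can iterate. This gives phantom morphisms
\[
\cdots\lra Y_2\xra{\ \pi_1\ }Y_1\xra{\ \pi_0\ }Y_0=Y
\]
with cones in $\sfC$. The composites $p_n\colon Y_n\to Y$ have cones in $\sfC$, and hence so does their product $p\colon\prod_{n\ge0}Y_n\to\prod_{n\ge0}Y$. Let $\theta$ and $\theta'$ be the endomorphisms of $\prod_nY_n$ and $\prod_nY$ with $n$th components
\[
\pr_n-\pi_n\pr_{n+1}\qquad\text{and}\qquad\pr_n-\pr_{n+1},
\]
respectively. Then $\theta'p=p\theta$. Since the $\pi_n$ are phantom, $\wh\theta$ is the identity, and so $\theta$ is an isomorphism. Therefore both $p$ and $\theta'p$ have cones in $\sfC$. By the octahedral axiom, so does $\theta'$. But $\theta'$ is a split epimorphism with kernel $Y$, so $Y\in\sfC$.
\end{proof}

\begin{remark}
In \cite{BIK12,BIKP:coloc}, statements of this kind are obtained from perfect cogenerators in the sense of Krause~\cite{Krause:brown}. Theorem~\ref{th:pure} does not require $\mcQ$ to be perfect. A related result of Saor\'in and \v{S}\v{t}ov\'i\v{c}ek \cite[Corollary~6.9]{SS} says that ${}^\perp Q$ is generated by a set when $Q$ is pure-injective.
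\end{remark}

We now return to the monoidal setting.

\begin{corollary}
\label{co:pure}
If $\sfC=\Coloc^{\Hom}(\mcQ)$ for a class $\mcQ$ of pure-injective objects, then $\sfC=({}^\perp\sfC)^\perp$.
\end{corollary}

\begin{proof}
The objects of $\overline{\mcQ}$ are pure-injective by Lemma~\ref{le:phantom}(3), so $\Coloc(\overline{\mcQ})=({}^\perp\overline{\mcQ})^\perp$. By Remark~\ref{re:closure}, this subcategory is Hom closed and contained in $\sfC$, so it equals $\sfC$. In particular ${}^\perp\sfC={}^\perp\overline{\mcQ}$, and the assertion follows.
\end{proof}

\subsection*{Minimality}
Here is a local form of the main theorem. It concerns a single minimal subcategory and assumes nothing about the rest of $\sfT$.

\begin{proposition}
\label{pr:local}
Let $\sfL$ be a minimal tensor closed localising subcategory containing a non-zero weak ring, and let $M\notin\sfL^\perp$. Then $\Coloc^{\Hom}(M)$ contains $\lhom(X,Y)$ and $\rhom(X,Y)$ for all $X\in\sfL$ and $Y\in\sfT$.
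\end{proposition}

\begin{proof}
By Proposition~\ref{pr:exist} and minimality, $\sfL=\Loc^\otimes(E)$ for a point object $E$. The tensor closed subcategory ${}^\perp\Coloc^{\Hom}(M)$ does not contain $\sfL$, so it does not contain $E$. By Corollary~\ref{co:dichotomy}, $\Coloc^{\Hom}(M)$ contains $\sfC:=\Coloc^{\Hom}(E)$.

As $E\notin{}^\perp\sfC$, minimality gives $\sfL\cap{}^\perp\sfC=0$. Hence $X\otimes N=0=N\otimes X$ for all $X\in\sfL$ and $N\in{}^\perp\sfC$. The function objects in question therefore lie in $({}^\perp\sfC)^\perp$, which is $\sfC$ by Corollary~\ref{co:pure}.
\end{proof}

\subsection*{Colocalising and localising subcategories}
The global form is an equivalence between two generation properties.

\begin{theorem}
\label{th:equivalence}
The following conditions on $\sfT$ are equivalent.
\begin{enumerate}[\quad\rm(1)]
\item Every tensor closed localising subcategory equals $\Loc^\otimes(\mcQ)$ for a set $\mcQ$ of point objects.
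\item Every Hom closed colocalising subcategory equals $\Coloc^{\Hom}(\mcQ)$ for a set $\mcQ$ of point objects.
\end{enumerate}
When they hold, $\sfL\mapsto\sfL^\perp$ and $\sfC\mapsto{}^\perp\sfC$ are mutually inverse bijections between the two kinds of subcategory.
\end{theorem}

\begin{proof}
(1) $\Rightarrow$ (2): Let $\sfC$ be a Hom closed colocalising subcategory. Let $\mcQ$ be the set of point objects in $\sfC$, and put $\sfC_0=\Coloc^{\Hom}(\mcQ)$. A point object in ${}^\perp\sfC_0$ is not in $\mcQ$, so it is in ${}^\perp\sfC$ by Corollary~\ref{co:dichotomy}. Applying (1) to ${}^\perp\sfC_0$, we get ${}^\perp\sfC_0\subseteq{}^\perp\sfC$. With Corollary~\ref{co:pure} this gives
\[
\sfC\subseteq({}^\perp\sfC)^\perp\subseteq({}^\perp\sfC_0)^\perp=\sfC_0\subseteq\sfC.
\]
Thus (2) holds, and also $\sfC=({}^\perp\sfC)^\perp$. By (1) and Remark~\ref{re:closure}, every tensor closed localising subcategory satisfies \eqref{eq:double}. This proves the last assertion as well.

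(2) $\Rightarrow$ (1): It suffices to treat $\sfL_1=\Loc^\otimes(X)$ for a single object $X$. Let $\mcQ$ be the set of point objects in $\sfL_1$, and put $\sfL_0=\Loc^\otimes(\mcQ)$. Both $\sfL_0$ and $\sfL_1$ satisfy \eqref{eq:double}. So Corollary~\ref{co:dichotomy} shows that a point object is in $\sfL_i^\perp$ if and only if it is not in $\sfL_i$, that is, not in $\mcQ$. Hence $\sfL_0^\perp=\sfL_1^\perp$ by (2), and $\sfL_0=\sfL_1$ by \eqref{eq:double}.
\end{proof}

The following argument is standard in the theory of stratification.

\begin{lemma}
\label{le:localising}
Suppose that $\sfT$ is stratified by $\{\sfT_x\}_{x\in\mcX}$. Then $\sfL\mapsto\{x\mid\sfT_x\subseteq\sfL\}$ is a bijection from the tensor closed localising subcategories to the subsets of $\mcX$. Its inverse takes $\mcV$ to $\sfT_\mcV:=\Loc(\bigcup_{x\in\mcV}\sfT_x)$.
\end{lemma}

\begin{proof}
Each $\sfT_\mcV$ is tensor closed, by Remark~\ref{re:closure}. Given $\sfL$, put $\mcV=\{x\mid\sfT_x\subseteq\sfL\}$ and let $X\in\sfL$. For each $x$ one has $X\otimes\sfT_x\subseteq\sfL\cap\sfT_x$, which is zero unless $x\in\mcV$. So $X\otimes-$ takes every $\sfT_x$, and hence all of $\sfT$, into $\sfT_\mcV$. Thus $X\in\sfT_\mcV$, and $\sfL=\sfT_\mcV$.

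Now let $\mcV\subseteq\mcX$ be arbitrary and $y\notin\mcV$. Choose a non-zero weak ring $W\in\sfT_y$. For $x\in\mcV$ one has $W\otimes\sfT_x\subseteq\sfT_y\cap\sfT_x=0$, so $W\otimes\sfT_\mcV=0$. Since $W\otimes W\neq0$, it follows that $\sfT_y\not\subseteq\sfT_\mcV$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main} and Corollary~\ref{co:perp}]
By Proposition~\ref{pr:exist} and minimality, each $\sfT_x$ equals $\Loc^\otimes(E)$ for a point object $E$. Lemma~\ref{le:localising} then shows that condition (1) of Theorem~\ref{th:equivalence} holds, and this gives Corollary~\ref{co:perp}. Combining that corollary with Lemma~\ref{le:localising}, we see that
\[
\sfC\longmapsto\{x\in\mcX\mid\sfT_x\not\subseteq{}^\perp\sfC\}
\]
is a bijection from the Hom closed colocalising subcategories to the subsets of $\mcX$. The set on the right is $\bigcup_{M\in\sfC}\cosupp(M)$.
\end{proof}

\section{Support and cosupport}
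\label{se:support}

In this section we deduce Corollary~\ref{co:standard} and give some applications. The weak rings that are needed come from localising compact objects.

\begin{lemma}
\label{le:rings}
Let $\sfN$ be a tensor closed localising subcategory and $C\to K$ a morphism with cone in $\sfN$, where $C$ is compact and $0\neq K\in\sfN^\perp$. Then $C^*\otimes K$ is a non-zero weak ring.
\end{lemma}

\begin{proof}
For every $Y$, the cone of $C\otimes Y\to K\otimes Y$ is in $\sfN$, so the induced map $\Hom(K\otimes Y,K)\to\Hom(C\otimes Y,K)$ is bijective. Thus $C^*\otimes K\cong\lhom(K,K)$. This is a weak ring by Lemma~\ref{le:end}, and its unit is non-zero since $K\neq0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:standard}]
The support of a subcategory is the union of the supports of its objects, so the given bijection preserves inclusions. For $x\in\mcX$, let $\sfT_x$ be the tensor closed localising subcategory with support $\{x\}$. Any smaller one has empty support and is zero, so $\sfT_x$ is minimal. The subcategory generated by all the $\sfT_x$ has support $\mcX$, so it is $\sfT$. In view of Theorem~\ref{th:main}, two things remain to be checked in each case: that $\sfT_x$ contains a non-zero weak ring, and that $x$ is in the given cosupport of $M$ if and only if $M\notin\sfT_x^\perp$.

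(1) We use the following facts from \cite[Sections~4--6]{BIK08}. For each homogeneous prime $\fp$ of $R$, and each specialisation closed set $\mcV$ of such primes, there are exact functors $\gam_\fp$ and $\gam_\mcV$ on $\sfT$ that preserve coproducts. The support of $X$ is $\{\fp\mid\gam_\fp X\neq0\}$. If $X$ has support $\{\fq\}$, then $\gam_\fq X\cong X$, and $\gam_\mcV X$ is $X$ or $0$ according as $\fq\in\mcV$ or not. For $\mcV=\{\fq\mid\fq\not\subseteq\fp\}$ there are exact triangles
\[
\gam_\mcV X\lra X\lra X_\fp\lra\Sigma\gam_\mcV X\qquad\text{with }X_\fp\in(\gam_\mcV\sfT)^\perp.
\]

Since the $\sfT_\fq$ generate $\sfT$, these facts give $\gam_\fp\sfT=\sfT_\fp$. They also show that the localising subcategory $\gam_\mcV\sfT$ is generated by the $\sfT_\fq$ with $\fq\in\mcV$, so it is tensor closed. The category $\gam_\fp\sfT$ is generated by objects $C_\fp$ with $C$ compact, namely localised Koszul objects \cite[Section~3]{BIK11}. Choose one that is non-zero. By Lemma~\ref{le:rings}, the object $C^*\otimes C_\fp$ is a non-zero weak ring in $\sfT_\fp$. Finally, the cosupport of $M$ is defined in \cite{BIK12} as $\{\fp\mid\lam^\fp M\neq0\}$, where $\lam^\fp$ is right adjoint to $\gam_\fp$. By adjunction, $\lam^\fp M=0$ if and only if $M\in\sfT_\fp^\perp$.

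In the other two cases $\sfT$ is symmetric. We write $\hom$ for the function object, and note that
\begin{equation}
\label{eq:hom}
\hom(X,M)=0\quad\Longleftrightarrow\quad M\in\Loc^\otimes(X)^\perp.
\end{equation}

(2) We use the following facts from \cite{BF,BHS}. A Thomason subset $\mcV$ of $\Spc\Tc$ gives an exact triangle $e_\mcV\to\one\to f_\mcV\to\Sigma e_\mcV$ of tensor idempotents. The subcategory $e_\mcV\otimes\sfT$ is localising and tensor closed, its right orthogonal is $f_\mcV\otimes\sfT$, and a compact object belongs to it if and only if its support is contained in $\mcV$. As the spectrum is weakly noetherian, each point can be written $\{\mcP\}=\supp(C)\setminus\mcV$ with $C$ compact and $\mcV$ Thomason. The idempotent $g_\mcP=e_{\supp(C)}\otimes f_\mcV$ does not depend on these choices. The support and cosupport of $M$ consist of the points with $g_\mcP\otimes M\neq0$ and with $\hom(g_\mcP,M)\neq0$, respectively, and $g_\mcP$ has support $\{\mcP\}$.

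Thus $\sfT_\mcP=\Loc^\otimes(g_\mcP)$, and the claim about cosupport follows from \eqref{eq:hom}. The object $K=f_\mcV\otimes C\cong g_\mcP\otimes C$ lies in $\sfT_\mcP$, and it is non-zero because $\supp(C)\not\subseteq\mcV$. Lemma~\ref{le:rings}, with $\sfN=e_\mcV\otimes\sfT$, provides the weak ring.

(3) Each homological prime $\mcB$ has an associated weak ring $E_\mcB$. The homological support and cosupport of $M$ consist of the primes with $\hom(M,E_\mcB)\neq0$ and with $\hom(E_\mcB,M)\neq0$, respectively, and $E_\mcB$ has support $\{\mcB\}$; see \cite[Section~1]{BHSZ}. So $\sfT_\mcB=\Loc^\otimes(E_\mcB)$, and \eqref{eq:hom} applies again.
\end{proof}

\begin{remark}
In setting (2) the result also holds one point at a time, even when $\sfT$ is not stratified: if $\Loc^\otimes(g_\mcP)$ is minimal, then so is the Hom closed colocalising subcategory $\hom(g_\mcP,\sfT)$. Indeed, the construction of the weak ring above did not use stratification. A non-zero $M$ in $\hom(g_\mcP,\sfT)$ satisfies $\hom(g_\mcP,M)\cong M\neq0$, so Proposition~\ref{pr:local} applies by \eqref{eq:hom}.
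\end{remark}

\subsection*{Hopf algebras}
Let $H$ be a finite dimensional Hopf algebra over a field $k$. Its stable module category $\StMod H$ is a rigidly compactly generated monoidal triangulated category, and the graded commutative algebra $\Ext^*_H(k,k)$ acts on it. The two function objects are $\Hom_k(X,M)$, with actions defined using the antipode and its inverse. The radical filtration of $X$ induces a finite filtration of each function object, whose factors are products of modules $S\otimes_kM$ or $M\otimes_kS$ with $S$ simple. So a colocalising subcategory is Hom closed if and only if it is stable under tensoring with simple modules on both sides. Corollary~\ref{co:standard}(1) therefore reads as follows.

\begin{corollary}
\label{co:hopf}
Let $R$ be a noetherian graded subalgebra of $\Ext^*_H(k,k)$. Suppose that support over $R$ classifies the tensor closed localising subcategories of $\StMod H$ by the subsets of $\Proj R$. Then cosupport classifies, by the same subsets, the colocalising subcategories that are stable under tensoring with simple modules on both sides.\qed
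\end{corollary}

For the group algebra of a finite group scheme $G$ and $R=H^*(G,k)$, the hypothesis is the main theorem of \cite{BIKP:strat}. That paper also identifies cosupport with $\pi$-cosupport. So \cite[Theorem~1.1]{BIKP:coloc} is recovered as the cocommutative case of Corollary~\ref{co:hopf}.

\subsection*{Further examples}
We end with three categories whose localising subcategories have been classified, so that our results apply unconditionally.

\begin{example}
Let $G$ be a unipotent finite supergroup scheme over a field $k$ of characteristic $p\ge3$, and let $\Pi$ be the parity shift. The simple modules are $k$ and $\Pi k$. So, as above, being tensor closed or Hom closed amounts to being stable under $\Pi$. By \cite[Theorem~1.1]{BIKP:super}, support classifies the $\Pi$-stable localising subcategories of $\StMod kG$ by the subsets of $\Proj H^{*,*}(G,k)$. The noetherian subring $H^{*,0}(G,k)$ contains the square of every bihomogeneous element, so it gives the same spectrum and the same supports. By Corollary~\ref{co:standard}(1), cosupport classifies the $\Pi$-stable colocalising subcategories of $\StMod kG$ by the subsets of $\Proj H^{*,*}(G,k)$.
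\end{example}

\begin{example}
G\'omez~\cite{Gomez} proved that the big derived category of permutation modules of a finite group, over any commutative noetherian ring, is stratified by its Balmer spectrum. By Corollary~\ref{co:standard}(2) it is costratified. The case of a field is in \cite{BCHS}.
\end{example}

\begin{example}
Let $G$ be a compact Lie group and $R$ a commutative ring spectrum whose module category is stratified by its Balmer spectrum $\mcX_R$. Let $R_G$ be the inflation of $R$ to $G$-spectra. By \cite{BHSZ}, homological support classifies the tensor closed localising subcategories of $R_G$-modules by the subsets of $\coprod_{(H)}\mcX_R$, with one copy of $\mcX_R$ for each conjugacy class of closed subgroups. By Corollary~\ref{co:standard}(3), the same subsets classify the Hom closed colocalising subcategories. In \cite{BCHS} this was obtained for $R=H\bbQ$, and for finite $G$ when the category of $R$-modules is costratified with noetherian spectrum.
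\end{example}

\end{document}
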